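# Collapsed Einstein Manifolds With Bounded Covering Geometry and No Nilpotent Structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the nilpotent structure theory of Cheeger–Fukaya–Gromov does not extend to collapsed manifolds with non-collapsed universal covers, even for Einstein metrics. In every dimension $n\ge7$ we construct collapsing positive Einstein manifolds whose universal covers do not collapse and which have no singular nilpotent fibration along the collapsed direction. In even dimensions they have positive Euler characteristic. With only a lower Ricci bound, such examples exist for all $n\ge4$. This disproves a conjecture of Rong.

## 0. Introduction

A Riemannian $n$-manifold is $\epsilon$-collapsed when all its unit balls have volume below $\epsilon$. By Cheeger–Fukaya–Gromov ([CG1,2], [CFG]), a sufficiently collapsed manifold with $|\sec|\le1$ decomposes into infra-nilmanifolds of positive dimension, the orbits of a nilpotent structure, and these orbits account for the short loops. In particular, a compact one has Euler characteristic zero.

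A bound on Ricci curvature does not suffice for such a structure ([An1]). Huang–Kong–Rong–Xu [HKRX] proposed that it should persist when $\operatorname{Ric}\ge-(n-1)$ and the collapse can be undone by passing to local covers. Let $\tilde x$ be a lift of $x$ to the universal cover of $B(x,\rho)$. They considered two conditions, imposed at every $x$:

$$\operatorname{vol}(B(\tilde x,\rho))\ge v>0,\tag{I}$$

$$\text{for all } r\le\rho,\ B(\tilde x,r)\text{ is }\delta r\text{-close to a Euclidean } r\text{-ball}.\tag{II}$$

Closeness is in the Gromov–Hausdorff sense, and $\delta$ is small. Condition (II) implies (I).

Under (I), a manifold of small diameter is an infra-nilmanifold ([HKRX]), and a collapse to a compact Riemannian manifold is a bundle with infra-nil fibers ([HKRX], [Hu], [Ro]). Under (II), J. Wang [Wa] recently obtained singular fibrations over arbitrary compact limits, as well as nilpotent collapsing structures. What remains is (I) with a singular limit, where the following was expected.

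**Conjecture** (Rong, [Ro, (0.6.2)]). *Let compact $n$-manifolds $M_i$ with $\operatorname{Ric}\ge-(n-1)$ and (I) collapse to a compact space $X$. For $i$ large there is a continuous Gromov–Hausdorff approximation $M_i\to X$ whose fibers are infra-nilorbifolds, such that every short geodesic loop can be deformed by a short homotopy to a non-trivial loop in the fiber through its base point.*

We show that the theory fails under (I), even if the metric is Einstein and the global universal cover $\tilde M$ is non-collapsed.

**Theorem A** (Collapsed Einstein manifolds without nilpotent structures). *For every even $n\ge8$, there are $v>0$ and compact $n$-manifolds $(M_i,g_i)$ such that*

$$\operatorname{Ric}_{g_i}=(n-1)g_i,\qquad \operatorname{vol}(\tilde M_i)\ge v,\qquad \operatorname{vol}(M_i)\to0,\tag{E}$$

*and $\chi(M_i)>0$. Hence $M_i$ admits no nilpotent structure of positive rank, and no sufficiently collapsed metric with $|\sec|\le1$.*

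Note that (E) implies (I). Indeed, the $\rho$-ball in a local universal cover maps onto a $\rho$-ball in $\tilde M_i$ by a local isometry, and Bishop–Gromov comparison applies on $\tilde M_i$.

To include odd dimensions, we keep track of the collapsed direction. Consider the following property of a decomposition of $M$ into fibers or orbits:

$(*)$ *For every $x\in M$, some shortest non-contractible loop at $x$ is homotopic in $M$ to a loop in the fiber or orbit through $x$.*

When these loops are short, $(*)$ is weaker than the last requirement of the Conjecture.

**Theorem B** (No singular nilpotent fibrations). *For every $n\ge7$, there are compact $n$-manifolds $M_i$ satisfying (E) such that:*

*(B1) Every point lies on a non-contractible loop of length at most $\epsilon_i$, where $\epsilon_i\to0$.*

*(B2) No continuous map from $M_i$ to a metric space has infra-nilorbifold fibers satisfying $(*)$.*

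*(B3) No nilpotent structure on $M_i$, pure or mixed, satisfies $(*)$.*

With only a lower bound on Ricci curvature, the failure occurs on a fixed manifold and starts in dimension four.

**Theorem C** (Ricci curvature bounded below). *Let $M^4=(S^1\times S^3)\#\mathbb{CP}^2$, and let $M^n=M^4\times S^{n-4}$ for $n\ge5$. There are $v,D>0$, $\epsilon_i\to0$ and metrics $g_i$ on $M^n$ such that*

$$\operatorname{Ric}_{g_i}\ge-\epsilon_i,\quad \operatorname{diam}(g_i)\le D,\quad \operatorname{vol}(g_i)\to0,\quad \operatorname{vol}(B(\tilde x,1))\ge v\quad\forall\,\tilde x\in\tilde M^n,$$

*and (B1)–(B3) hold. If $n$ is even, then $\chi(M^n)>0$.*

Thus the Conjecture is false for all $n\ge4$, and the Reifenberg hypothesis in Theorems C and D of [HKRX] cannot be replaced by a volume bound.

*Remark 0.1.* The introduction of [HKRX] also refers to nilpotent structures under a two-sided Ricci bound. By Theorem A, a general result of that kind needs more than (I). We do not decide the two-sided case for $n=5,6$. For $n$ odd, we make no claim about nilpotent structures that do not satisfy $(*)$.

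Let us describe the proof of Theorems A and B. For $p=2,3$, the spherical join of a circle with $S^p\times S^3/\mathbb Z_q$ is Einstein and singular along the circle. We resolve the singularity at scale $\epsilon$ with Böhm's Ricci-flat metric on $\mathbb R^{p+1}\times S^3/\mathbb Z_q$. This metric oscillates about its asymptotic cone, and its phase matches that of a Jacobi field on the join for a sequence $\epsilon\to0$.

The resolved region contains closed geodesics of length $2\pi\epsilon/q$. At each of $m\approx2\pi/\epsilon$ equally spaced points of the circle, we perform surgery on twelve of these geodesics, using the Schwarzschild metric. The main point is a linear estimate that is uniform in both $q$ and $\epsilon$. It allows us to solve the Einstein equation with $q$ *fixed* and $m\to\infty$. The volume then stays bounded below, and $\mathbb Z_m$ acts freely. The quotients collapse, and each retains twelve surgeries.

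The use of the oscillation to close up Einstein metrics is due to Böhm [Bö1]. Schwarzschild surgery on short circles was used by Anderson [An1] for metrics of bounded Ricci curvature. Perturbing black hole fillings to Einstein metrics goes back to Anderson [An2] and Bamler [Ba], for hyperbolic cusps. Theorem C is simpler, and adapts Perelman's construction [Pe].

In Section 1, we give the topological obstruction and describe the model spaces. In Section 2, we prove Theorems A–C. In the Appendix, we prove two lemmas on the Böhm and Schwarzschild metrics.

## 1. Preliminaries

### a. Nilpotent structures and twisted cohomology

An *infra-nilorbifold* is a space $N/\Lambda$, where $N$ is a simply connected nilpotent Lie group, $\Lambda\subset N\rtimes\operatorname{Aut}(N)$, and $\Lambda_0=\Lambda\cap N$ is a lattice in $N$ of finite index in $\Lambda$.

We use the following features of a nilpotent structure on a compact manifold (see [HKRX]). There is a finite open cover $\{U_j\}$. Each $U_j$ is partitioned into compact infra-nilmanifolds, which are the fibers of a continuous map to a locally compact Hausdorff space. An overlap is a union of fibers of either partition, and on it one partition refines the other. The orbit at $x$ is the largest fiber through $x$. The rank is positive if all orbits have positive dimension.

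**Theorem 1.1** ([CG1,2], [CR]). *There is $\epsilon(n)>0$ such that a compact $n$-manifold has $\chi=0$ if it admits a nilpotent structure of positive rank, or an $\epsilon(n)$-collapsed metric with $|\sec|\le1$.*

**Lemma 1.2.** *Let $\mathcal E$ be a flat complex line bundle over a compact Riemannian $n$-manifold $M$. Assume that:*

*(1.2.1) The holonomy group has no element of prime order $\le n+1$.*

*(1.2.2) At every point, all shortest non-contractible loops have non-trivial holonomy.*

*(1.2.3) $H^*(M;\mathcal E)\ne0$.*

*Then $M$ satisfies (B2) and (B3).*

*Proof.* Let $F=N/\Lambda\subset M$ be a fiber or orbit satisfying $(*)$. We first show that $H^*(F;\mathcal E)=0$.

By (1.2.2), $\mathcal E|_F$ defines a non-trivial character $\nu$ of $\Lambda$. The finite group $\Lambda/\Lambda_0$ acts faithfully on a lattice in $N/[N,N]$, whose rank is at most $n$. So the primes dividing its order are at most $n+1$, and $\nu|_{\Lambda_0}$ is non-trivial by (1.2.1).

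It follows that $H^*(\Lambda_0;\mathbb C_\nu)=0$. If $\nu$ is non-trivial on the center, this holds because central elements act trivially on cohomology. Otherwise, apply the Hochschild–Serre spectral sequence of the center and induct on the nilpotency class. Taking $\Lambda/\Lambda_0$-invariants gives $H^*(F;\mathcal E)=0$.

If (B2) failed, the Leray spectral sequence would now give $H^*(M;\mathcal E)=0$, contradicting (1.2.3).

Suppose that (B3) fails. For a set $S$ of indices, let $M_S$ consist of the points that lie in exactly those $U_j$ with $j\in S$. It is locally closed, and it is a union of fibers of the coarsest partition indexed by $S$. These fibers are orbits, so the Leray spectral sequence gives $H_c^*(M_S;\mathcal E)=0$. The long exact sequences of the open filtration $\bigcup_{|S|\ge k}M_S$ give the same contradiction. ∎

### b. The linearized Einstein equation

For symmetric 2-tensors $h$ and 1-forms $\xi$, put

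$$Ph=\nabla^*\nabla h-2\mathring Rh,\qquad P\xi=\nabla^*\nabla\xi-\operatorname{Ric}(\xi),\qquad \mathcal Bh=-\operatorname{div}h+\tfrac12d\operatorname{tr}h.$$

Here $\mathring Rg=\operatorname{Ric}$. Let $\delta^*\xi$ be the symmetric part of $\nabla\xi$. The following identities are standard ([Be], [Bi]):

$$D\operatorname{Ric}(h)+\delta^*\mathcal Bh=\tfrac12(Ph+\operatorname{Ric}\circ h+h\circ\operatorname{Ric}),\quad \mathcal B\operatorname{Ric}=0,\quad 2\mathcal B\delta^*\xi=P\xi.\tag{1.3}$$

On a Ricci-flat manifold, $Ph=0$ implies that $\operatorname{tr}h$ is harmonic and $\nabla^*\nabla\operatorname{div}h=0$. If $h$ and $\nabla h$ tend to zero at infinity, the maximum principle shows that $h$ is *TT*, that is, trace free and divergence free.

We also use removal of singularities. Suppose that a solution of $Ph=0$ is bounded by $C\operatorname{dist}^{-a}$ near a submanifold of codimension greater than $a+2$. A cutoff argument shows that it is a distributional solution, so it extends smoothly.

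Consider $g=dr^2+\sum f_j(r)^2g_j$, with round factors of dimension $d_j$, and put $\kappa_j=f_j'/f_j$. In an adapted orthonormal frame with sectional curvatures $k_{\alpha\beta}$, we have

$$(\mathring Rh)_{\alpha\alpha}=\sum_{\beta\ne\alpha}k_{\alpha\beta}h_{\beta\beta},\qquad (\mathring Rh)_{\alpha\beta}=-k_{\alpha\beta}h_{\alpha\beta}\quad(\alpha\ne\beta).$$

In particular, $\|\mathring R\|\le\max_\alpha\sum_\beta|k_{\alpha\beta}|$. Call $h$ *diagonal* if it has eigenvalue $x_0(r)$ on $\partial_r$ and $x_j(r)$ on the $j$-th factor. Then $Ph$ is diagonal, and

$$\begin{aligned}(\nabla^*\nabla h)_0&=-\Delta x_0+2\textstyle\sum d_j\kappa_j^2(x_0-x_j),\\ (\nabla^*\nabla h)_j&=-\Delta x_j+2\kappa_j^2(x_j-x_0),\\ \operatorname{div}h&=\big(x_0'+\textstyle\sum d_j\kappa_j(x_0-x_j)\big)dr.\end{aligned}\tag{1.4}$$

**Lemma 1.5.** *Let $g=ds^2+a^2g_{S^k}+b^2g_{S^l}$ be a smooth Ricci-flat metric on $\mathbb R^{k+1}\times S^l$. Let $\varphi(s)$ be a smooth solution of $\Delta\varphi=k+l+1$, and put $J=g-\operatorname{Hess}\varphi$. The smooth diagonal TT solutions of $Ph=0$ are the multiples of $J$.*

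*Proof.* Since $g$ is Ricci-flat, $P\operatorname{Hess}\varphi=-\operatorname{Hess}\Delta\varphi$ and $\operatorname{div}\operatorname{Hess}\varphi=d\Delta\varphi$. So $J$ is such a solution. Its eigenvalue on $S^l$ at $s=0$ is $1$.

Let $h$ be another, with eigenvalues $x_0,x_a,x_b$. Subtracting a multiple of $J$, assume that $x_b(0)=0$. The trace and divergence conditions give

$$kx_a=-x_0-lx_b,\qquad (a^{k+1}b^lx_0)'=l(\kappa_b-\kappa_a)a^{k+1}b^lx_b.$$

Hence $\sup_{[0,s]}|h|\le C\sup_{[0,s]}|x_b|$ for small $s$. By (1.4), $|\Delta x_b|\le C|h|$, so $\sup_{[0,s]}|x_b|\le Cs^2\sup_{[0,s]}|h|$. Thus $h$ vanishes near $s=0$, and then everywhere by ODE uniqueness. ∎

### c. The model spaces

Until the proof of Theorem C, let

$$p\in\{2,3\},\quad d=p+3,\quad n=d+2,\quad \gamma=\tfrac{d-1}2,\quad \zeta=-\gamma+\tfrac{\sqrt{-1}}2\sqrt{(d-1)(9-d)}.$$

Thus $\zeta$ is a *non-real* root of $\zeta^2+(d-1)\zeta+2(d-1)=0$. On a region of scale $\ell$, the notation $T=O(f)$ will include the bounds $|\nabla^kT|\le C_k\ell^{-k}f$.

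Give $Y=S^p\times S^3$ the metric

$$g_Y=a_0^2g_{S^p}+b_0^2g_{S^3},\qquad a_0^2=\tfrac{p-1}{d-1},\quad b_0^2=\tfrac2{d-1},$$

which has $\operatorname{Ric}=(d-1)g_Y$. Put

$$g_C=dr^2+r^2g_Y,\qquad g_{\rm cone}=dt^2+g_C,$$

$$g_{\rm join}=dr^2+\cos^2r\,dt^2+\sin^2r\,g_Y\qquad(0<r\le\tfrac\pi2,\ t\in\mathbb R/2\pi\mathbb Z).$$

The cone is Ricci-flat. The join is smooth at $r=\pi/2$ and has $\operatorname{Ric}=(n-1)g_{\rm join}$.

Let $K$ be the diagonal tensor with eigenvalue $3$ on $S^p$, $-p$ on $S^3$, and $0$ on $\partial_r,\partial_t$. Write $f=r$ on the cone and $f=\sin r$ on the join. By (1.4), $u(r)K$ is TT and

$$P(uK)=-\big(\Delta u+2(d-1)f^{-2}u\big)K.\tag{1.6}$$

The diagonal tensors with equal eigenvalues on $S^p$ and $S^3$ are also preserved by $P$. On them, $P$ is given by the same formulas as when $Y$ is replaced by the unit sphere $S^d$.

Böhm [Bö2] constructed a complete Ricci-flat metric

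$$g_B=ds^2+a(s)^2g_{S^p}+b(s)^2g_{S^3},\qquad b(0)=1,$$

on $\mathbb R^{p+1}\times S^3$. We need the following quantitative information, proved in the Appendix.

**Lemma 1.7.** *We have $0\le b'\le1$ and $\|\mathring R\|\le18b^{-2}$. There are $s_0\in\mathbb R$ and $A\in\mathbb C\setminus\{0\}$ such that, as $r=s+s_0\to\infty$,*

$$g_B=g_C+\operatorname{Re}(Ar^\zeta)K+O(r^{-2\gamma}),\qquad J=-\tfrac12\operatorname{Re}(\zeta Ar^\zeta)K+O(r^{-2\gamma}).$$

The first two bounds also hold on the cone and the join, with $b=b_0f$, because there all $|k_{\alpha\beta}|\le2b^{-2}$.

On the join, the equation $P(uK)=0$ reads

$$u''+(d\cot r-\tan r)u'+2(d-1)u/\sin^2r=0.$$

The solutions smooth at $r=\pi/2$ form a line. At $r=0$ the indicial roots are $\zeta$ and $\bar\zeta$. So we may choose a generator $u_*$ of this line with

$$u_*=\operatorname{Re}(A_*r^\zeta)+O(r^{2-\gamma}),\qquad |A_*|=|A|.\tag{1.8}$$

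The last model is the Ricci-flat Schwarzschild metric on $\mathbb R^2\times S^d$,

$$g_S=F\,d\tau^2+F^{-1}d\rho^2+\rho^2g_{S^d},\qquad F=1-\rho^{1-d},\quad \rho\ge1,$$

where $\tau$ has period $4\pi/(d-1)$. We write $\rho=|x|$ with $x\in\mathbb R^{d+1}$. The next lemma is related to the analysis of static perturbations in [IK]. We give a direct proof in the Appendix.

**Lemma 1.9.** *Let $h$ be a symmetric 2-tensor or a 1-form with $P_{g_S}h=0$ and $|h|\le C\rho^{-1/2}$. Assume that $h$ is invariant under translations in $\tau$, and under a subgroup of $O(d+1)$ that fixes no non-zero vector. Then $h=0$.*

### d. Perelman's caps

The first statement below is Perelman's gluing lemma (see [BWW] for details). The second is obtained by gluing his core to his neck.

**Theorem 1.10** ([Pe]). *(1.10.1) Suppose that two manifolds have isometric compact boundaries, that $\operatorname{Ric}>0$ near these boundaries, and that the sum of the second fundamental forms is positive definite. Then the glued metric can be smoothed, keeping $\operatorname{Ric}>0$, by an arbitrarily $C^0$-small change near the interface.*

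*(1.10.2) There is $r_P\in(0,1)$ with the following property. Let $d\theta^2+f(\theta)^2g_{S^2}$, $0\le\theta\le\pi R$, be a metric on $S^3$ with $\sec>1$, $R\ge\frac12$ and $\max f<r_P$. Then it is the boundary metric of a metric with $\operatorname{Ric}>0$ on $\mathbb{CP}^2$ minus a ball, whose boundary has principal curvatures greater than $1$.*

## 2. Proof of Theorems A–C

### a. Symmetric solutions on the model spaces

View $S^3$ as the unit quaternions. Let $\operatorname{Pin}(2)=\{e^{\mathbf i\tau}\}\cup\{\mathbf je^{\mathbf i\tau}\}$ act from the left, and let the binary icosahedral group $I^*$ act from the right. We place the icosahedron in the imaginary quaternions so that $\mathbf i$ is a vertex. Call a tensor *symmetric* if it is invariant under $t\mapsto-t$ and under

$$H=O(p+1)\times\operatorname{Pin}(2)\times I^*.$$

From now on, "2-tensor" means a section of $S^2T^*$.

**Lemma 2.1.** *Let $h$ be a symmetric 2-tensor with $Ph=0$.*

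*(2.1.1) On $dt^2+g_B$, if $h$ has period $1$ in $t$ and $|h|\le C(1+s)^{-\gamma}$, then $h=cJ$ with $c\in\mathbb R$.*

*(2.1.2) On the cone, if $h$ is independent of $t$ and $|h|\le Cr^{-\gamma}$, then $h=\operatorname{Re}(Zr^\zeta)K$ with $Z\in\mathbb C$.*

*(2.1.3) On the join, if $h$ is independent of $t$ and $|h|\le Cr^{-\gamma}$, then $h=cu_*K$ with $c\in\mathbb R$.*

*In each case, a 1-form satisfying the same assumptions vanishes.*

*Proof.* In (2.1.1), the $k$-th Fourier coefficient in $t$ satisfies $\Delta|h_k|^2\ge2(4\pi^2k^2-36)|h_k|^2$, by Lemma 1.7. It decays, so it vanishes for $k\ne0$. Thus $h$ is independent of $t$ in all three cases.

We will use a maximum principle. Let $\psi(r)\ge0$ be continuous and obey the bound assumed for $|h|$. Suppose that wherever $\psi>0$, it is smooth and $\Delta\psi>0$. Then $\psi=0$. For $g_B$ this follows from decay. On the cone or the join, if $\psi>0$ and $\psi'<0$ at some point, integration towards $r=0$ gives $\psi\ge cr^{1-d}$, contrary to the bound. So $\psi$ is non-decreasing. It then vanishes on the cone by decay, and on the join because it cannot have a positive maximum at $r=\pi/2$.

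Let $h_1$ be $h$ minus its average over all right translations of $S^3$. By Klein's description of the icosahedral invariants, $\operatorname{Sym}^k\mathbb C^2$ has no non-zero $I^*$-fixed vector for $0<k<12$. The Casimir operator acts on this space by $k(k+2)$. So, for an orthonormal left-invariant frame $X_j$ of the unit $S^3$,

$$\textstyle\sum\|\mathcal L_{X_j}h_1\|^2\ge168\|h_1\|^2,$$

where $\|\cdot\|$ is the normalized $L^2$ norm over an $S^3$ fiber.

The endomorphism $\nabla X_j$ rotates two orthogonal planes, at rates $1$ and $b'$. Hence $|\nabla_{X_j}h_1-\mathcal L_{X_j}h_1|\le2|h_1|$, and

$$\textstyle\sum\|\nabla_{X_j/b}h_1\|^2\ge(\sqrt{168}-2\sqrt3)^2b^{-2}\|h_1\|^2\ge90b^{-2}\|h_1\|^2.$$

The zeroth order term of $P$ has norm at most $36b^{-2}$, on both 2-tensors and 1-forms. By Kato's inequality in the $r$ direction, $\psi=\|h_1\|$ satisfies $\Delta\psi\ge54b^{-2}\psi$. Thus $h_1=0$.

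The symmetries now force a 2-tensor $h$ to be the sum of a diagonal tensor and $x(r)b^2\Upsilon$. Here $\Upsilon=3\theta^2-g_{S^3}$, and $\theta$ is dual to the unit Hopf field. The tensor $\Upsilon$ is TT on $S^3$, and by invariance $\nabla^*\nabla\Upsilon=c_0\Upsilon$ with $c_0\ge0$. On $xb^2\Upsilon$, the operator $\nabla^*\nabla$ acts by $-\Delta+c_0b^{-2}+2\kappa_b^2$, and $\mathring R$ acts by $\kappa_b^2-b^{-2}$. Hence $\Delta x=(c_0+2)b^{-2}x$. The maximum principle applied to $|x|$ shows that $h$ is diagonal. A 1-form is similarly reduced to $x(r)dr$.

In (2.1.1), the $dt^2$ component of $h$ is harmonic and decays, so it vanishes. The rest is TT for $g_B$, and Lemma 1.5 applies. A 1-form vanishes because its norm is subharmonic and decays.

In the other two cases, write $h=uK+h_2$, where $h_2$ has equal eigenvalues on $S^p$ and $S^3$. By (1.6), $u$ has the stated form. Replacing $Y$ by $S^d$, we view $h_2$ as a solution on $\mathbb R^n\setminus\mathbb R$ or on $S^n\setminus S^1$. The singularity is removable, since $\gamma<d-1$.

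On $\mathbb R^n$, the components of $h_2$ are harmonic, independent of $t$, and decaying, so they vanish. On $S^n$, $P=\nabla^*\nabla+2$ on trace free tensors, and $P=-\Delta-2(n-1)$ on the trace. The spectrum of $-\Delta$ begins with $0,n,2(n+1)$, so $h_2=0$.

The same argument applies to $x(r)dr$. On $S^n$ it is the differential of a solution of $-\Delta\phi=2(n-1)\phi$, and hence vanishes. ∎

### b. The approximate Einstein metrics

Let $q$ be a large integer, and put $\beta=(d-1)/(2q)$. Call $\epsilon>0$ *admissible* if

$$\epsilon\le\beta^3,\qquad A_*\epsilon^{\zeta+\gamma}=A.$$

Since $\zeta+\gamma$ is imaginary and non-zero, and $|A_*|=|A|$, there are arbitrarily small admissible $\epsilon$ for each $q$. Let $m$ be the least prime $\ge2\pi/\epsilon$, and put $L=2\pi/(m\epsilon)$. By the prime number theorem, $L\to1$ as $\epsilon\to0$.

We work at the scale of $g_B$. Thus $t$ has period $2\pi/\epsilon=mL$, and the Einstein constant will be $\lambda=(n-1)\epsilon^2$. Constants $C$ are independent of $q$ and $\epsilon$.

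*Resolving the join.* Put $u_\epsilon(r)=\epsilon^\gamma u_*(\epsilon r)$, and

$$g_{\rm in}=dt^2+g_B,\qquad g_{\rm out}=dr^2+\cos^2(\epsilon r)dt^2+\epsilon^{-2}\sin^2(\epsilon r)g_Y+u_\epsilon K.$$

Let $r_1=\epsilon^{-1/4}$. By Lemma 1.7, (1.8) and admissibility, on $r_1\le r\le2r_1$ both metrics equal

$$g_{\rm cone}+\operatorname{Re}(Ar^\zeta)K+O(r^{-2\gamma}+\epsilon^2r^2).$$

Interpolate there with a cutoff function of $r/r_1$. This gives a metric $\hat g$ on $S^{p+2}\times S^3$. For a fixed large $R_0$,

$$\hat g=g_{\rm cone}+O(r^{-\gamma}+\epsilon^2r^2),\qquad R_0\le r\le\epsilon^{-1}.\tag{2.2}$$

The error $\operatorname{Ric}_{\hat g}-\lambda\hat g$ is $O(\epsilon^2)$ for $r\le r_1$, and $O(\epsilon^2+r^{-2\gamma-2})$ on the interpolation region. For $r\ge2r_1$ it is $O(r^{-2\gamma-2})$, because $u_\epsilon K$ solves the linearized Einstein equation on the rescaled join. Since $2\le\gamma\le\frac52$, these bounds give

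$$\operatorname{Ric}_{\hat g}-\lambda\hat g=O\big(\epsilon^{1/4}(1+s)^{-\gamma-3}\big),\qquad s=r-s_0.\tag{2.3}$$

*The surgeries.* The metric $\hat g$ is invariant under $G=D_m\times H$, where the dihedral group $D_m$ acts by $t\mapsto\pm t+kL$. Let $C_0$ be the circle $\{t=0,\ s=0\}\times\{e^{\mathbf i\tau}\}$. Its $G$-orbit consists of $12m$ circles: for each $t\in L\mathbb Z$, the fibers of $z\mapsto z^{-1}\mathbf iz$ over the twelve vertices.

Near $C_0$, use the coordinates

$$(\tau,x)\mapsto(t,y,e^{\mathbf i\tau}e^{z}),\qquad x=(t,y,z)\in\mathbb R\times\mathbb R^{p+1}\times\operatorname{span}(\mathbf j,\mathbf k)=\mathbb R^{d+1},$$

where $|y|=s$. Put $\rho=|x|$. The coefficients of $\hat g$ in these coordinates do not depend on $\tau,q,\epsilon$, and $\hat g=d\tau^2+|dx|^2+O(\rho)$.

The stabilizer of $C_0$ is generated by translations in $\tau$, the reflection of $t$, the group $O(p+1)$, and conjugation by elements of $\operatorname{Pin}(2)\cap I^*$. It therefore acts by maps $(\tau,x)\mapsto(\pm\tau+c,Ox)$ with $O\in O(d+1)$. Conjugation by $e^{\mathbf i\pi/5}$ rotates $z$ through $2\pi/5$. So the elements of the stabilizer that leave $\tau$ unchanged have no common non-zero fixed vector $x$.

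Fix a small $\rho_0$ such that the $12m$ translates of the tube $\{\rho<\rho_0\}$ are embedded and disjoint. Divide by the normal subgroup $\mathbb Z_q\subset\{e^{\mathbf i\tau}\}$ of $G$. Now $\tau$ has period $2\pi/q=4\pi\beta/(d-1)$. This is the period of the rescaled Schwarzschild metric with $F=1-(\beta/\rho)^{d-1}$.

In each tube, replace $\{\rho\le\beta^{1/2}\}$ by the part $\{\beta\le\rho\le\beta^{1/2}\}\cong D^2\times S^d$ of that metric. Interpolate on $\beta^{1/2}\le\rho\le2\beta^{1/2}$, where both metrics equal $d\tau^2+|dx|^2+O(\beta^{1/2})$. The stabilizer acts by isometries of the Schwarzschild metric, so we obtain a compact manifold $(\tilde M,g)$ with an isometric $G$-action. In a tube,

$$g=d\tau^2+|dx|^2+O\big(\rho+(\beta/\rho)^{d-1}\big),\qquad 2\beta\le\rho<\rho_0.\tag{2.4}$$

*Weighted norms.* Define a scale and two weights by

$$(\ell,w,w_*)=\begin{cases}(\rho,\ \rho^{-1/2},\ \rho^{-1/2})&\text{in the tubes},\\ (1+s,\ (1+s)^{-\gamma},\ (1+s)^{-\gamma-1})&\text{elsewhere}.\end{cases}$$

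We have $|\nabla^k\operatorname{Rm}|\le C_k\ell^{-2-k}$. For a fixed small $c$, each of the three functions varies by a bounded factor on $B(x,c\ell(x))$.

Pull back a tensor $h$ by $\exp_x$ to the ball of radius $c\ell(x)$ in $T_x\tilde M$. Let $|h|_{k;x}$ be its $C^{k,1/2}$ norm there, with each seminorm of order $j$ multiplied by $\ell(x)^j$. After rescaling, these balls have uniformly bounded geometry, so Schauder estimates on them are uniform. Put

$$\|h\|=\sup_x w^{-1}|h|_{2;x},\qquad \|f\|_*=\sup_x w_*^{-1}\ell^2|f|_{0;x}.$$

Let $E=\operatorname{Ric}_g-\lambda g$. On the interpolation region of a tube, $E=O(\beta^{1/2}\rho^{-2})$. Inside that region, $E=-\lambda g$. With (2.3) and $\epsilon\le\beta^3$, we obtain

$$\|E\|_*\le C\beta^{3/4},\qquad w\le\beta^{-1/2},\qquad w^2\le\beta^{-1/2}w_*.\tag{2.5}$$

### c. The uniform linear estimate

**Theorem 2.6.** *There are $q_0$ and $C$ such that, for all $q\ge q_0$ and all admissible $\epsilon$, every $G$-invariant 2-tensor or 1-form $h$ on $\tilde M$ satisfies $\|h\|\le C\|Ph\|_*$.*

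*Proof.* The Schauder estimates give $\|h\|\le C(\sup w^{-1}|h|+\|Ph\|_*)$. If the theorem fails, there are therefore $q_i\to\infty$, admissible $\epsilon_i$, and $h_i$ with

$$\sup w^{-1}|h_i|=1,\qquad \|h_i\|\le C,\qquad \|Ph_i\|_*\to0.$$

We pass to subsequences freely. Away from the surgeries, we lift $h_i$ from $S^3/\mathbb Z_{q_i}$ to $S^3$. When rescaling a metric, we rescale tensors so as to preserve their pointwise norms. All limits are in $C^2_{\rm loc}$ and solve $Ph=0$.

*Step 1: the two ends of the neck.* The $h_i$ converge on $dt^2+g_B$ away from the surgery circles. The limit is symmetric, has period $1$, and is bounded by $Cw$. The circles have codimension $d+1$, so the singularities are removable. By (2.1.1), the limit is $c_1J$.

After the metric is multiplied by $\epsilon_i^2$, the tensors $\epsilon_i^{-\gamma}h_i$ converge on the join. The limit is symmetric and bounded by $Cr^{-\gamma}$. It is independent of $t$, because $m_i\to\infty$. By (2.1.3), it is $c_2u_*K$.

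For 1-forms both limits are zero, and Step 2 is not needed.

*Step 2: $c_1=c_2=0$.* For $R_0\le r\le\epsilon_i^{-1}$, let $v_i(r)$ be the mean of $\langle h_i,K\rangle/|K|^2$ over the level set of $r$, computed with $g_{\rm cone}$. By (2.2) and the choice of $w_*$,

$$|P_{g_{\rm cone}}h_i|\le Cr^{-\gamma-2}(r^{-1}+\epsilon_i^2r^2).$$

Averaging over $O(2)\times O(p+1)\times O(4)$ commutes with $P_{g_{\rm cone}}$ and produces diagonal tensors. So (1.6) gives

$$|r^2v_i''+d\,rv_i'+2(d-1)v_i|\le Cr^{-\gamma}(r^{-1}+\epsilon_i^2r^2).$$

Since $\zeta\notin\mathbb R$, there is a unique $Z_i(r)\in\mathbb C$ with

$$v_i=\operatorname{Re}(Z_ir^\zeta),\qquad rv_i'=\operatorname{Re}(\zeta Z_ir^\zeta).$$

Then $\operatorname{Re}(Z_i'r^\zeta)=0$, and $\operatorname{Re}(\zeta rZ_i'r^\zeta)$ is the expression just estimated. Thus $|rZ_i'|\le C(r^{-1}+\epsilon_i^2r^2)$, and

$$|Z_i(R')-Z_i(R)|\le C(R^{-1}+\epsilon_i^2R'^2),\qquad R_0\le R\le R'\le\epsilon_i^{-1}.\tag{2.7}$$

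Fix $R$ large and $\eta$ small. Step 1, Lemma 1.7, (1.8) and admissibility give

$$\limsup_i|Z_i(R)+\tfrac12c_1\zeta A|\le CR^{-\gamma},\qquad \limsup_i|Z_i(\eta/\epsilon_i)-c_2A|\le C\eta^2.$$

Apply (2.7) with $R'=\eta/\epsilon_i$, and then let $R\to\infty$ and $\eta\to0$. We get $c_2=-\frac12c_1\zeta$. Since $c_1,c_2$ are real and $\zeta$ is not, $c_1=c_2=0$. Using (2.7) again,

$$Z_i(R_i)\to0\quad\text{whenever } R_i\to\infty\text{ and }\epsilon_iR_i\to0.\tag{2.8}$$

*Step 3: the contradiction.* Choose $x_i$ with $|h_i|(x_i)\ge\frac12w(x_i)$, and put $\ell_i=\ell(x_i)$. Using $G$, assume that $|t(x_i)|\le1$, and that $x_i$ lies in the tube of $C_0$ if it lies in any tube. Multiply the metric by $\ell_i^{-2}$ and divide $h_i$ by $w(x_i)$. The limit of these tensors is non-zero. There are five cases.

(i) $\ell_i/\beta_i$ is bounded. The limit lives on the Schwarzschild space and is bounded by $C\rho^{-1/2}$. It is invariant under the stabilizer of $C_0$, so it vanishes by Lemma 1.9.

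(ii) $\ell_i/\beta_i\to\infty$ and $\ell_i\to0$. Unwrap $\tau$. By (2.4), the components of the limit are harmonic functions on $\mathbb R^{d+1}\setminus\{0\}$, bounded by $C|x|^{-1/2}$. They extend over $0$ and decay, so they vanish.

(iii) $\ell_i$ is bounded away from $0$ and $\infty$. The limit vanishes because $c_1=0$.

(iv) $\ell_i\to\infty$ and $\epsilon_i\ell_i\to0$. By (2.2), the limit lives on the cone. It is independent of $t$, since the rescaled periods tend to zero. It vanishes by (2.1.2) and (2.8).

(v) $\epsilon_i\ell_i$ is bounded away from $0$. The limit vanishes because $c_2=0$.

Each case gives a contradiction. ∎

### d. Proof of Theorems A and B

**Lemma 2.9.** *For $q$ large and every admissible $\epsilon$, there is a smooth $G$-invariant metric $g'$ on $\tilde M$ with $\operatorname{Ric}_{g'}=\lambda g'$ and $|g'-g|\le C\beta^{1/4}$.*

*Proof.* The operator $P$ is elliptic, self-adjoint, and commutes with $G$. By Theorem 2.6 it is injective on invariant tensors. So it is invertible on them, and $\|P^{-1}f\|\le C\|f\|_*$.

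Following [Bi], we solve

$$\operatorname{Ric}_{g+h}-\lambda(g+h)+\delta^*_{g+h}\mathcal B_gh=0.\tag{2.10}$$

By (1.3), the left side is $E+\frac12Ph+Q(h)$, where $Q(h)$ is $\frac12(E\circ h+h\circ E)$ plus terms at least quadratic in $h$. By (2.5), as long as $\beta^{-1/2}\|h_j\|$ is small,

$$\|Q(h_1)-Q(h_2)\|_*\le C\beta^{-1/2}\big(\|E\|_*+\|h_1\|+\|h_2\|\big)\|h_1-h_2\|.$$

Fix $C_1$ large. For $q$ large, $h\mapsto-2P^{-1}(E+Q(h))$ maps the ball $\|h\|\le C_1\beta^{3/4}$ of invariant tensors to itself, with Lipschitz constant $O(\beta^{1/4})$. Its fixed point solves (2.10) and satisfies $|h|\le C\beta^{1/4}$. It is smooth by elliptic regularity.

Put $g'=g+h$ and $\xi=\mathcal B_gh$. Applying $\mathcal B_{g'}$ to (2.10) gives $P_{g'}\xi=0$. By Theorem 2.6 for 1-forms and (2.5),

$$\|\xi\|\le C\|(P_g-P_{g'})\xi\|_*\le C\beta^{-1/2}\|h\|\,\|\xi\|\le C\beta^{1/4}\|\xi\|.$$

For $q$ large, $\xi=0$. So $g'$ is Einstein. ∎

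*Proof of Theorems A and B.* First let $n=7$ or $8$. Fix $q$ so large that Lemma 2.9 holds with $\frac12g\le g'\le2g$. Let $\epsilon\to0$ through admissible values, and give $\tilde M$ the metric $\epsilon^2g'$, which has Einstein constant $n-1$.

On $\{\epsilon r\ge1\}$, the metrics $\epsilon^2g$ converge to a fixed region of the join modulo $\mathbb Z_q$. Hence $\operatorname{vol}(\tilde M)\ge v>0$, with $v$ independent of $\epsilon$.

Each surgery circle generates the fundamental group of $X=S^{p+2}\times S^3/\mathbb Z_q$, so $\tilde M$ is simply connected. Let $X^\circ$ be the complement of the tubes. With complex coefficients, $H_j(X^\circ)=H_j(X)=0$ for $j=1,2$. Therefore

$$H_2(\tilde M)\cong H_2(\tilde M,X^\circ)\cong\mathbb C^{12m},\tag{2.11}$$

with one summand for each tube. Each surgery replaces $S^1\times D^{d+1}$ by $D^2\times S^d$. So for $n=8$, where $d=6$, we have $\chi(\tilde M)=24m$.

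Let $\Theta\in G$ be the translation $t\mapsto t+L$ composed with left multiplication by $e^{2\pi\mathbf i/(qm)}$. It has order $m$ on $\tilde M$. For $0<k<m$, the map $\Theta^k$ moves every tube to a different tube. It has no fixed point outside the tubes, since it has none on $S^3/\mathbb Z_q$. Thus $M=\tilde M/\langle\Theta\rangle$ is an Einstein manifold with universal cover $\tilde M$, and

$$\operatorname{vol}(M)\le\operatorname{vol}(S^n)/m\to0.$$

This proves (E). For $n=8$ we have $\chi(M)=24$, and Theorem 1.1 gives Theorem A.

In the metric $\epsilon^2g'$, each tube has diameter $O(\epsilon)$. The translation in $t$ moves points by $O(\epsilon)$, and the Hopf rotation moves them by $O(1/m)=O(\epsilon)$. So $\Theta$ has displacement $O(\epsilon)$ everywhere, which is (B1).

Let $\mathcal E$ be the flat line bundle of a non-trivial character of $\pi_1(M)=\mathbb Z_m$. Since $m>n+1$ is prime, (1.2.1) and (1.2.2) hold. The group $\mathbb Z_m$ permutes the summands in (2.11) freely, so $H_2(\tilde M)$ is twelve copies of the regular representation. Hence $\dim H^2(M;\mathcal E)=12$, and Lemma 1.2 gives (B2) and (B3).

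For a dimension at least $9$, take the example of the same parity in dimension $7$ or $8$. Multiply it by an even-dimensional round sphere with the same Einstein constant, and rescale. This preserves (E) and (B1), and doubles $\chi$. By the Künneth formula, Lemma 1.2 still applies. ∎

### e. Proof of Theorem C

First let $n=4$. Put $a=r_P/2$. For $\kappa>0$ small, let

$$r_0=\kappa^2,\quad y_0=\sin r_0,\quad \alpha=\kappa^5,\quad \eta=a^{1/\alpha},\quad f(y)=y(1+y^2/\eta^2)^{-\alpha/2}.$$

The function $f$ is odd, with $f'(0)=1$. For $y>0$, direct differentiation gives

$$f''\le0,\qquad 0<f'\le1,\qquad 1-\alpha\le yf'/f\le1.$$

Also $f(y)/y=a(\eta^2+y^2)^{-\alpha/2}\to a$ uniformly on $[y_0,1]$ as $\kappa\to0$. The metric

$$dr^2+\cos^2r\,dt^2+f(\sin r)^2g_{S^2},\qquad 0\le r\le2\kappa,\quad t\in\mathbb R/4r_0\mathbb Z,$$

is smooth on $S^1\times D^3$. By the inequalities above, it has $\sec\ge1-\alpha$.

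The $(r,t)$ half-plane has curvature $1$. Let $\Omega$ be the 4-ball lying over the half-disc of radius $r_0$ about $(0,0)$. With $y=y_0\sin\theta$, its boundary has the metric

$$y_0^2d\theta^2+f(y)^2g_{S^2},\qquad 0\le\theta\le\pi.$$

The principal curvatures of $\partial\Omega$ are $\cot r_0$ and $(yf'/f)\cot r_0\le\cot r_0$. Its radial and tangential sectional curvatures are

$$\frac{yf'-y_0^2\cos^2\theta\,f''}{y_0^2f}\ge\frac{1-\alpha}{y_0^2},\qquad \frac{1-f'^2\cos^2\theta}{f^2}\ge\frac1{y_0^2}.$$

Both exceed $\cot^2r_0$, because $\alpha<y_0^2$.

After lengths are multiplied by $\cot r_0$, the boundary satisfies the assumptions of (1.10.2): we have $R=\cos r_0$, and the maximal radius $f(y_0)\cot r_0$ tends to $a<r_P$. By Theorem 1.10, we can replace $\Omega$ by $\mathbb{CP}^2$ minus a ball, keeping $\operatorname{Ric}>0$. Mean curvature comparison puts every point of this cap within distance $\tan r_0$ of its boundary. So the cap has diameter $O(\kappa^2)$.

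Now multiply lengths by $\kappa^{-1}$. The $t$-circle has period $4\kappa$. On $1\le r\le2$, the coefficients of the metric converge smoothly to those of $dr^2+dt^2+a^2r^2g_{S^2}$. Interpolate to this metric there. Then continue by $dr^2+dt^2+b(r)^2g_{S^2}$, where $b$ is a fixed concave function that equals $ar$ on $[1,2]$ and closes up smoothly at $r=4$. This last metric has $\sec\ge0$.

We obtain metrics on $(S^1\times S^3)\#\mathbb{CP}^2$ with $\operatorname{Ric}\ge-o(1)$, bounded diameter and volume $O(\kappa)$. Every point lies on a loop of length $O(\kappa)$ that generates $\pi_1=\mathbb Z$. In the universal cover, the region $2\le r\le4$ is independent of $\kappa$ and lies within bounded distance of every point. Bishop–Gromov comparison then bounds the volumes of all unit balls from below.

For $n\ge5$, take the product with the unit sphere $S^{n-4}$. Let $\mathcal E$ be the flat line bundle on $M^4$ with holonomy $2$ on a generator, pulled back to $M^n$. Since $\chi(M^4)=1$, we have $H^*(M^4;\mathcal E)\ne0$. So $H^*(M^n;\mathcal E)\ne0$ by the Künneth formula.

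A non-contractible loop of length less than $2\pi$ projects to a non-contractible loop in $M^4$, so (1.2.2) holds. Lemma 1.2 now gives (B2) and (B3). Finally, $\chi(M^n)\in\{1,2\}$ for $n$ even. ∎

## Appendix

*Proof of Lemma 1.7.* Put $x=a'/a$, $y=b'/b$, $k_a=(1-a'^2)/a^2$ and $k_b=(1-b'^2)/b^2$. The Ricci-flat equations are

$$\begin{gathered}x'+(px+3y)x=(p-1)a^{-2},\qquad y'+(px+3y)y=2b^{-2},\\ p(p-1)k_a+6k_b=6pxy.\end{gathered}\tag{A.1}$$

*The curvature bound.* The functions $a^pb^3x$ and $a^pb^3y$ increase from $0$, so $x,y>0$ for $s>0$. Besides $k_a$ and $k_b$, the sectional curvatures are $-xy$ and

$$k_{0a}=-a''/a=3xy-(p-1)k_a,\qquad k_{0b}=-b''/b=pxy-2k_b.$$

Thus $a''<0$ wherever $a'>1$, and likewise for $b$. Hence $a',b'\le1$. This gives $0\le k_b\le b^{-2}$ and, by (A.1), $0\le(p-1)k_a\le6xy$.

It follows that $x'/x\le3y-x$. So $z=b^2xy$ satisfies

$$b^2y\,z'/z\le-(p+1)z+2b'^2+2\le4-(p+1)z.$$

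Since $z(0)=2/(p+1)$, we get $z\le4/(p+1)$. In particular $pxy\le3b^{-2}$ and $|k_{0b}|\le3b^{-2}$.

We can now bound the row sums $\sum_\beta|k_{\alpha\beta}|$. For a direction in $S^p$ the sum is at most $12xy\le16b^{-2}$. For a direction in $S^3$ it is at most $8b^{-2}$. For $\partial_s$ it equals $6|k_{0b}|\le18b^{-2}$, because $pk_{0a}+3k_{0b}=0$. Thus $\|\mathring R\|\le18b^{-2}$.

*The asymptotics* (cf. [Bö1,2]). Write

$$a=a_0We^{3u/2},\qquad b=b_0We^{-pu/2},\qquad \Phi(u)=(pe^{-3u}+3e^{pu})/d.$$

Then $W'>0$. Let a dot denote $d/d\sigma$, where $d\sigma=ds/W$. From (A.1),

$$W'^2=\Phi(u)+\frac{3p}{4(d-1)}\dot u^2,\qquad \ddot u+(d-1)W'\dot u+\frac{2(d-1)}{3p}\Phi'(u)=0.$$

This is an autonomous system for $(u,\dot u)$. The function $\Phi$ is proper and strictly convex, with minimum $\Phi(0)=1$ and $\Phi''(0)=3p$. Along a solution,

$$\frac{d}{d\sigma}W'^2=-\frac{3p}2W'\dot u^2.$$

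So $W'$ is bounded for $s\ge1$, and hence $\sigma\to\infty$ as $s\to\infty$. By LaSalle's principle, $(u,\dot u)\to(0,0)$.

The linearization at the origin has eigenvalues $\zeta,\bar\zeta$. In a suitable linear complex coordinate the system reads $\dot Z=\zeta Z+O(|Z|^2)$. Our solution is non-constant, since $u\to-\infty$ as $s\to0$. Integrating $\dot Z/Z$ gives

$$u=\operatorname{Re}(A_1e^{\zeta\sigma})+O(e^{-2\gamma\sigma}),\qquad A_1\ne0.$$

Consequently $\frac d{d\sigma}\log W=W'=1+O(e^{-2\gamma\sigma})$. It follows that $W=ce^\sigma(1+O(e^{-2\gamma\sigma}))$, and that $W=r(1+O(r^{-2\gamma}))$ with $r=s+s_0$ for some $s_0$. This is the expansion of $g_B$. The bounds on derivatives follow from the ODE.

Finally, $\varphi'=(d+1)W^{-d}\int_0^sW^d=r(1+O(r^{-2\gamma}))$. The eigenvalues of $J$ are $1-\varphi''$, $1-\varphi'x$ and $1-\varphi'y$. Hence $J=-\frac12ru'K+O(r^{-2\gamma})$, as claimed. ∎

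*Proof of Lemma 1.9.* A 1-form vanishes because its norm is subharmonic and decays. Let $h$ be a 2-tensor. Interior estimates, with $\tau$ unwrapped, give $h=O(\rho^{-1/2})$ with derivatives. So $h$ is TT.

*Decay.* In the coordinates $(\tau,x)$, the components of $h$ are functions of $x$, and $g_S$ is flat up to $O(\rho^{1-d})$. Their Euclidean Laplacians are therefore $O(\rho^{-d-3/2})$, which is integrable at infinity in $\mathbb R^{d+1}$. After cutting off near $\rho=1$, the components are the Newtonian potentials of their Laplacians. So $h=O(\rho^{1-d})$. The Laplacians are then $O(\rho^{-2d})$, and

$$h_{\alpha\beta}=c_{\alpha\beta}\rho^{1-d}+O(\rho^{-d})$$

with constants $c_{\alpha\beta}$. The condition $\operatorname{div}h=0$ forces all of these except $c_{\tau\tau}$ to vanish. Then $\operatorname{tr}h=0$ gives $c_{\tau\tau}=0$. Thus $h=O(\rho^{-d})$.

*A closed system for two components.* Let $N=\sqrt F\,\partial_\rho$ and $e=\partial_\tau/\sqrt F$. Put

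$$T=h(e,e),\quad R=h(N,N),\quad \kappa=\frac{F'}{2\sqrt F},\quad y=\frac{\sqrt F}\rho,\quad \mu=\kappa y=\frac{d-1}2\rho^{-d-1}.$$

Let $e_j$ be an orthonormal frame tangent to $S^d$. Then $\nabla_eN=\kappa e$, $\nabla_ee=-\kappa N$ and $\nabla_{e_j}N=ye_j$. The sectional curvature is $d\mu$ on the $\mathbb R^2$ factor, $-\mu$ on mixed planes, and $\rho^{-d-1}$ on planes tangent to $S^d$.

Since $h$ is trace free,

$$\mathring Rh(e,e)=\mu((d+1)R+T),\qquad \mathring Rh(N,N)=\mu((d+1)T+R).$$

Since $h$ is independent of $\tau$ and divergence free,

$$(\nabla_eh)(e,N)=\kappa(R-T),\qquad \textstyle\sum_j(\nabla_{e_j}h)(e_j,N)=-N(R)-\kappa(R-T).$$

Expand $\Delta T$ and $\Delta R$ by the product rule, and use these identities and $Ph=0$. The result is

$$\begin{aligned}L_1(T,R)&:=-\Delta T+(2\kappa^2-2\mu)T-\big(2\kappa^2+2(d+1)\mu\big)R=0,\\ L_2(T,R)&:=-\Delta R-4yN(R)+\big(2\kappa^2-6\mu-2(d+1)y^2\big)R\\ &\qquad-\big(2\kappa^2+2(d-1)\mu+2y^2\big)T=0.\end{aligned}$$

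Both coupling coefficients are negative, so the maximum principle applies to this system. We expand $T$ and $R$ in spherical harmonics on $S^d$.

*Degree $0$.* Average $h$ over $O(d+1)$ and $\tau\mapsto-\tau$. The result is diagonal, so it is a multiple of $J$ by Lemma 1.5. But $J(e,e)=1-\kappa N(\varphi)\to1$ at infinity. So the multiple is zero.

*Degree $1$.* These components vanish, because $T$ and $R$ are invariant under a group that fixes no non-zero vector.

*Degree at least $2$.* Now let $T(\rho),R(\rho)$ denote the coefficients of a real harmonic with eigenvalue $\nu\ge2(d+1)$. In $L_1,L_2$, replace $-\Delta$ by its radial part plus $\nu\rho^{-2}$. Let $\psi=\rho^{-\alpha}$ with $\alpha=d-\frac12$. Then

$$\rho^2L_1(\psi,\psi)/\psi=\nu+\alpha(d-1-\alpha)+\big(\alpha^2-(d+2)(d-1)\big)\rho^{1-d}\ge\frac{9-d}2>0,$$

where the minimum occurs at $\rho=1$. Moreover,

$$L_2(\psi,\psi)-L_1(\psi,\psi)=(2d-6)y^2\psi\ge0.$$

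Since $h=o(\psi)$, the supremum $c$ of $\max(|T|,|R|)/\psi$ is attained. Suppose that $c>0$. The functions $\tilde T=c\psi-T$ and $\tilde R=c\psi-R$ are non-negative and satisfy $L_j(\tilde T,\tilde R)>0$. After changing the sign of the harmonic if necessary, one of them vanishes somewhere.

If this happens at some $\rho>1$, the corresponding $L_j(\tilde T,\tilde R)$ is non-positive there, a contradiction. If it happens at $\rho=1$, then both vanish, since rotation invariance gives $T=R$ there. The sum $\tilde T+\tilde R$ is smooth on $\mathbb R^2$ and has a minimum at the origin. The singular terms $\kappa^2$ cancel in $L_1+L_2$. So as $\rho\to1$, the expression $(L_1+L_2)(\tilde T,\tilde R)$ tends to $-\Delta(\tilde T+\tilde R)\le0$. But its limit is at least $c(9-d)$, again a contradiction.

*The remaining components.* We have shown that $h(e,e)=h(N,N)=0$. So the trace of $h$ over $S^d$ also vanishes. On the remaining components, $\mathring R$ has eigenvalues $-d\mu$, $\mu$ and $-\rho^{-d-1}$. Hence, where $h\ne0$,

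$$\Delta|h|\ge-(d-1)\rho^{-d-1}|h|.$$

On the other hand, $\Delta\rho^{1-d}=-(d-1)^2\rho^{-d-1}\rho^{1-d}$. So $|h|/\rho^{1-d}$ has no positive maximum. It tends to zero at infinity, and therefore $h=0$. ∎

## References

[An1] M. T. Anderson, *Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem*, Duke Math. J. 68 (1992).

[An2] M. T. Anderson, *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. 73 (2006).

[Ba] R. H. Bamler, *Construction of Einstein metrics by generalized Dehn filling*, J. Eur. Math. Soc. 14 (2012).

[Be] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[Bi] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).

[Bö1] C. Böhm, *Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces*, Invent. Math. 134 (1998).

[Bö2] C. Böhm, *Non-compact cohomogeneity one Einstein manifolds*, Bull. Soc. Math. France 127 (1999).

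[BWW] B. Botvinnik, M. Walsh, D. Wraith, *Homotopy groups of the observer moduli space of Ricci positive metrics*, Geom. Topol. 23 (2019).

[CFG] J. Cheeger, K. Fukaya, M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992).

[CG1,2] J. Cheeger, M. Gromov, *Collapsing Riemannian manifolds while keeping their curvature bounded I, II*, J. Differential Geom. 23 (1986) and 32 (1990).

[CR] Q. Cai, X. Rong, *Collapsing construction with nilpotent structures*, Geom. Funct. Anal. 18 (2009).

[HKRX] H. Huang, L. Kong, X. Rong, S. Xu, *Collapsed manifolds with Ricci bounded covering geometry*, arXiv:1808.03774.

[Hu] H. Huang, *Fibrations, and stability for compact group actions on manifolds with local bounded Ricci covering geometry*, arXiv:2002.07383.

[IK] A. Ishibashi, H. Kodama, *Stability of higher-dimensional Schwarzschild black holes*, Prog. Theor. Phys. 110 (2003).

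[Pe] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30 (1997).

[Ro] X. Rong, *Collapsed manifolds with local Ricci bounded covering geometry*, arXiv:2211.09998.

[Wa] J. Wang, *Fibrations and nilpotent collapsing structure*, arXiv:2611.23726.
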